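\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\Ffin}{F_{\mathrm{fin}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\title[Borel's Growth Problem in Order Two]
{Borel's Growth Problem for Entire Functions:\\ Equations of Order Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

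\begin{document}

\begin{abstract}
In 1899, Borel proposed that solutions of algebraic differential
equations are dominated by iterated exponentials. This is false on
the real line. For entire solutions it is a long-standing
conjecture, and no general bound has been available beyond first
order. We prove the conjecture in order two: for every nonzero
polynomial $P$ there is $c>0$ such that each entire solution of
$P(z,f,f',f'')=0$ satisfies $|f(z)|\leq\exp\exp(|z|^c)$ for large
$|z|$. The bound comes from a structure theorem. An entire solution
of infinite order satisfies a homogeneous linear differential
equation whose coefficients are rational in $z,f,f',f''$ and solve
algebraic differential equations of first order.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An \emph{algebraic differential equation} of order at most $N$ is an
equation
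\begin{equation}\label{eq:ade}
 P(z,f,f',\ldots,f^{(N)})=0,
\end{equation}
where $P$ is a nonzero polynomial with complex coefficients. Borel
\cite{Borel} bounded the real solutions of first-order equations by a
double exponential and proposed that a taller tower should serve in
higher order. Vijayaraghavan \cite{Vij} showed that this fails
already for $N=2$. The function $(2-\cos x-\cos\alpha x)^{-1}$ solves
a second-order equation, and a suitable Liouville number $\alpha$
makes it exceed any prescribed function along a sequence \cite{BBV}.
Such examples have poles near the real axis, and they leave the
following conjecture untouched.
\begin{quote}
\emph{Every entire solution of \eqref{eq:ade} satisfies
$M(r,f)\leq\exp_N(r^c)$ for some $c>0$ and all large $r$.}
\end{quote}
Here $M(r,f)=\max_{|z|=r}|f(z)|$, and $\exp_N$ is the $N$th iterate
of the exponential. The growth problem is discussed by Bank
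\cite{Bank}, Rubel \cite{Rubel}, and Hayman \cite{Hayman96}, and it
appears in the collection of Hayman and Lingham
\cite[Problem~1.35]{HL}.

The case $N=1$ is due to P\'olya \cite{Polya}, and Gol'dberg
\cite{Goldberg} extended it to meromorphic solutions. For $N=2$,
Bank obtained estimates that involve the counting functions of the
zeros and poles of the solution; see \cite{Bank,Laine}. Steinmetz
\cite{Steinmetz} settled the case of equations homogeneous in
$f,f',f''$. Hayman \cite{Hayman96} proved that entire solutions have
finite order under a nondegeneracy condition on the terms of highest
degree. He singled out
\[
 ff''-(f')^2=k_0+k_1f+k_2f'+k_3f'',\qquad k_j\in\C(z),
\]
as a simple equation not covered by these results. Its solutions were
studied by Chiang and Halburd \cite{CH} and by Halburd and Wang
\cite{HW}. To our knowledge, no upper bound of any size was known for
the entire solutions of a general equation of order two.

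\subsection{The growth bound}

We prove the conjecture for $N=2$, with no condition on the equation
or on the zeros of the solution.

\begin{theorem}[Growth in order two]\label{thm:growth}
Let $P\in\C[z,X_0,X_1,X_2]$ be nonzero. There is a constant
$c=c(P)>0$ such that every entire solution of
\begin{equation}\label{eq:second}
 P(z,f,f',f'')=0
\end{equation}
satisfies
\[
 M(r,f)\leq\exp\exp(r^c)\qquad(r\geq r(f)).
\]
\end{theorem}

The double exponential cannot be lowered, and $c$ cannot be chosen
independently of $P$; see Proposition~\ref{prop:sharp}.

\subsection{The finite-order subfield}

The \emph{order} of a meromorphic function $g$ on $\C$ is
$\limsup_{r\to\infty}\log T(r,g)/\log r$, where $T(r,g)$ is the
Nevanlinna characteristic. For entire $g$, one may replace $T(r,g)$
by $\log M(r,g)$. The functions of finite order form a differential
field that is algebraically closed in the field of all meromorphic
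functions. We write $k=\C(z)$.

\begin{definition}
For an entire function $f$, let $F=k(f,f',f'',\ldots)$, and let
$\Ffin$ be the subfield of $F$ consisting of its elements of finite
order.
\end{definition}

Theorem~\ref{thm:growth} is a consequence of the following
description of the solutions of infinite order.

\begin{theorem}[Linearization]\label{thm:structure}
Let $f$ be an entire solution of \eqref{eq:second} of infinite order.
Then $\Ffin$ has transcendence degree one over $k$, and there are an
integer $m\geq1$ and $a_0,\ldots,a_{m-1}\in\Ffin$ such that
\begin{equation}\label{eq:linear}
 f^{(m)}+a_{m-1}f^{(m-1)}+\cdots+a_0f=0.
\end{equation}
In particular, each $a_j$ satisfies an algebraic differential
equation of order at most one.
\end{theorem}

Thus infinite order occurs only when the equation splits into two
successive equations of first order. If $P$ is irreducible and
involves $X_2$, let $F_P$ be the fraction field of
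$k[X_0,X_1,X_2]/(P)$, with the unique derivation extending $d/dz$
for which $X_0'=X_1$ and $X_1'=X_2$.

\begin{corollary}[A criterion for finite order]\label{cor:primitive}
Let $P$ be irreducible and involve $X_2$. Suppose that no
differential field between $k$ and $F_P$ has transcendence degree one
over $k$. Then every entire solution of \eqref{eq:second} has finite
order.
\end{corollary}

\subsection{Proof strategy}

Put $v=f'/f$. Where $f$ is much larger than $v$, the terms of highest
degree in \eqref{eq:second} give an approximate first-order equation
for $v$. This is the information used in the Wiman--Valiron method
\cite{Hayman74}. Near a point of maximum modulus, however, the
remaining terms of the equation are too small to be detected.

We therefore work at points where $|v|$ exceeds every power of $|z|$
and $|f|$ is only a fixed power of $|v|$. A selection argument in the
style of Zalcman \cite{Zalcman} provides such a point at which the
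rescaled solution has bounded exponential type. The differential
equation makes the rescaled solution periodic up to a slow drift. Its
high differences are then very small, as in the averaging theory of
maps close to the identity \cite{GV}. A periodic entire function of
exponential type is a trigonometric polynomial \cite{Boas}, and we
prove a quantitative form of this fact that tolerates the drift.

Over Robinson's asymptotic field \cite{LR}, these estimates become an
identity. It expresses $f$ as a Laurent polynomial in one exponential,
with coefficients in a large auxiliary differential field. The last
step shows that this auxiliary field contains an element of $F$
transcendental over $k$. The underlying geometric fact is classical:
on a surface, a moving family of curves on which an
infinite-dimensional linear system has bounded degree must be a
pencil. We give a direct algebraic proof. Gol'dberg's theorem then
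controls the coefficients of \eqref{eq:linear}.

\section{The logarithmic derivative at large values}
\label{sec:large}

\noindent
\textbf{Notation and conventions.}
From Section~\ref{subsec:scales} to the end of
Section~\ref{sec:field}, the solution $f$ is fixed, and the other
quantities depend on an integer $n$ tending to infinity. We usually
omit $n$ from the notation. Every assertion involving $n$ is made for
all sufficiently large $n$. Constants, including those implied by
$O(\cdot)$, $\ll$, and $\asymp$, may depend on $P$ and $f$, but not
on $n$. A subscript records any further dependence, which is then
also allowed in the threshold for $n$.

\subsection{Three preliminary estimates}

We recall the proof of Gol'dberg's theorem \cite{Goldberg}, because
we need its uniformity in the solution.

\begin{lemma}[Gol'dberg]\label{lem:goldberg}
Let $G\in\C[z,X_0,X_1]$ be nonzero. The meromorphic solutions on $\C$
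of $G(z,g,g')=0$ have order bounded in terms of $G$.
\end{lemma}
\begin{proof}
If $G$ does not involve $X_1$, the solutions are rational. Otherwise,
let $G_0(z,X_0)$ be its leading coefficient in $X_1$. Choose a closed
disc $D$ on which the leading coefficient of $G_0$ with respect to
$z$ has no zero. There is $s=s(G)\geq0$ such that
$|g'(z)|\leq|z|^s$ whenever $|z|$ is large and $g(z)\in D$. For
nonconstant $g$, the number $n(r,a)$ of $a$-points in $|z|\leq r$
therefore satisfies
\[
 \int_D n(r,a)\,dA(a)
 =\int_{|z|\leq r,\ g(z)\in D}|g'(z)|^2\,dA(z)=O(r^{2s+2}),
\]
where $dA$ is area measure. Averaging the first main theorem over
$a\in D$ gives $T(r,g)=O(r^{2s+2})$.
\end{proof}

The next lemma is a pointwise substitute for Wiman--Valiron theory.

\begin{lemma}[Contact point]\label{lem:contact}
Let $f$ be entire, and put $v=f'/f$. Suppose that
\[
 K:=\max_{|z-z_0|\leq\rho}
 \Bigl(1-\frac{|z-z_0|}{\rho}\Bigr)\log^+|f(z)|
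\]
is positive and is attained at a point $z_1$ with $r:=|z_1-z_0|>0$.
Put $u=\log|f(z_1)|$. Then $u\geq K$ and
\[
 |v(z_1)|=\frac{u}{\rho-r}=\frac{u^2}{K\rho}\geq\frac K\rho,
 \qquad
 |v'(z_1)|\leq\frac{2\rho}{rK}\,|v(z_1)|^2.
\]
\end{lemma}
\begin{proof}
Let $\beta(t)=K\rho/(\rho-t)$. We have
$\log|f(z)|\leq\beta(|z-z_0|)$ in the open disc, with equality at
$z_1$. The gradients agree there, so $|v(z_1)|=\beta'(r)$. This gives
the first formula.

At $z_1$, the Hessian of $\log|f|$ is at most that of
$\beta(|z-z_0|)$. The former has eigenvalues $\pm|v'(z_1)|$, and the
latter has eigenvalues $\beta''(r)$ and $\beta'(r)/r$. The second
formula follows, since $\beta''(r)=2\beta'(r)^2/u$ and
$\beta'(r)\geq K/\rho$.
\end{proof}

\begin{lemma}[Two constants]\label{lem:two}
Let $U$ be subharmonic near the disc $|s|\leq\rho$, and let
$A\leq B$. If $U\leq B$ on the disc and $U\leq A$ on its imaginary
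diameter, then
\[
 U(s)\leq A+2(B-A)\frac{|s|}{\rho}\qquad(|s|\leq\rho).
\]
\end{lemma}
\begin{proof}
In either half-disc, the harmonic measure of the semicircle at $s$ is
\[
 \frac2\pi\arctan\frac{2\rho\,|\Re s|}{\rho^2-|s|^2}
 \leq\frac4\pi\arctan\frac{|s|}\rho\leq\frac{2|s|}\rho.
\]
Apply the maximum principle.
\end{proof}

\subsection{Scales and the Newton polygon}\label{subsec:scales}

Fix an entire solution $f$ of \eqref{eq:second} of infinite order,
and put $v=f'/f$. By Lemma~\ref{lem:goldberg}, $f$ and $f'$ are
algebraically independent over $k$. Replace $P$ by an irreducible
factor that vanishes on $f$. Its degree $\ell$ in $X_2$ is positive,
and it is a minimal polynomial of $f''$ over $k(f,f')$.
Differentiating \eqref{eq:second} shows that $F=k(f,f',f'')$. Hence
$F$ has transcendence degree two over $k$ and is isomorphic to $F_P$
as a differential field.

\begin{lemma}[Choice of scales]\label{lem:scales}
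For each $n\geq2$ there are $R\geq n$ and a point $z_1$ with
$R/8<|z_1|<R/2$ such that, with $\Lambda:=R^n$, the following
inequalities hold at $z_1$:
\begin{equation}\label{eq:start}
 |v|\geq\Lambda^3,\qquad
 |v'|\leq8\Lambda^{-3}|v|^2,\qquad
 |v|^{1/2}\leq\log|f|\leq R|v|.
\end{equation}
\end{lemma}
\begin{proof}
The sequence $2^{-4nj}\log M(2^j,f)$, $j\geq1$, is unbounded. Choose
a large index $j$ at which it exceeds $1$ and all its earlier terms.
Then $r=2^j\geq\max\{n,4^7\}$ satisfies
\[
 \log M(r,f)\geq r^{4n},\qquad \log M(r,f)>2\log M(r/2,f).
\]
Put $R=4r$, and take $z_0=0$ and $\rho=2r$ in
Lemma~\ref{lem:contact}. Since $K\geq\frac12\log M(r,f)$, the contact
point satisfies $|z_1|>r/2$. Moreover,
$K/\rho\geq r^{4n-1}/4\geq\Lambda^3$. The lemma now gives
\eqref{eq:start}.
\end{proof}

We keep these $R$, $\Lambda$, and $z_1$. A fixed power of $R$ is
eventually smaller than any fixed positive power of $\Lambda$. We use
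this without further comment.

Define
\[
 H(z,\xi,a,y):=P\bigl(z,y,y\xi,y(a+\xi^2)\bigr),
\]
so that $H(z,v,v',f)=0$ away from the zeros of $f$. Let
$Q=\sum_{i,j}q_{ij}(z)\xi^ia^j$ be the leading coefficient of $H$
with respect to $y$. For $\sigma\in\Q$, put
\[
 \mu_\sigma:=\max\{i+\sigma j:q_{ij}\ne0\},\qquad
 Q_\sigma(z,\eta):=\sum_{i+\sigma j=\mu_\sigma}q_{ij}(z)\eta^j.
\]
Each $Q_\sigma$ is a nonzero polynomial.

\begin{lemma}[Newton polygon]\label{lem:newton}
There are constants $r_0,b,\kappa\geq1$ and $\delta>0$, and a finite
set $\Sigma\subset\Q$ containing $1$, with the following properties.
Suppose that
\begin{equation}\label{eq:range}
 r_0\leq|z|\leq R,\qquad|\xi|\geq\Lambda^{1/2},\qquad
 |y|\geq|\xi|^\kappa.
\end{equation}
Then $H(z,\xi,\cdot\,,y)$ has $\ell$ distinct roots. Each root $a$
with $|a|\leq|\xi|^2$ satisfies the following.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.7em]
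\item If $|a|\geq1$, then $R^{-b}\leq|a|\,|\xi|^{-\sigma}\leq R^b$
for some $\sigma\in\Sigma$.
\item If $a=\eta\xi^\sigma$ for some determination of $\xi^\sigma$,
where $\sigma\in\Sigma$, $\sigma\geq1$, and $|\eta|\leq2R^b$, then
$|Q_\sigma(z,\eta)|\leq|\xi|^{-\delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G\in\C[z,\xi]$ be a fixed nonzero polynomial of degree $d$ in
$\xi$. If $r_0$ is large enough, then \eqref{eq:range} implies
\begin{equation}\label{eq:poly-size}
 R^{-1}|\xi|^d\leq|G(z,\xi)|\leq R^{O(1)}|\xi|^d.
\end{equation}
We use this for finitely many $G$, including the nonzero $q_{ij}$.

As a polynomial in $a$ over $\C(z,\xi,y)$, $H$ is obtained from $P$
by an affine change of variable. It is therefore separable of degree
$\ell$. Let $D(z,\xi,y)\ne0$ be the product of its leading
coefficient and its discriminant. For large $\kappa$,
\eqref{eq:poly-size} shows that the highest power of $y$ dominates in
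$D$. Thus $D\ne0$ in the range \eqref{eq:range}, which proves the
first assertion.

If $|a|\leq|\xi|^2$, the coefficients of $H$ with respect to $y$ have
modulus at most $|\xi|^{O(1)}$. After increasing $\kappa$, the
equation $H=0$ gives
\begin{equation}\label{eq:Q-small}
 |Q(z,\xi,a)|\leq|\xi|^{-2}.
\end{equation}
Write $Q=\sum_jG_j(z,\xi)a^j$, and let $d_j$ be the degree in $\xi$
of a nonzero $G_j$. When $|a|\geq1$, each nonzero term has modulus at
least $1/R$. By \eqref{eq:Q-small}, the largest term is at most a
constant times another one. Hence
$|a|^{j'-j}=R^{O(1)}|\xi|^{d_j-d_{j'}}$ for some $j\ne j'$. This
proves (i), with $\Sigma$ consisting of $1$ and the quotients
$(d_j-d_{j'})/(j'-j)$.

For (ii), substitute $a=\eta\xi^\sigma$ in \eqref{eq:Q-small} and
divide by $\xi^{\mu_\sigma}$, noting that $\mu_\sigma\geq0$. Every
term not belonging to $Q_\sigma$ is bounded by $R^{O(1)}$ times a
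fixed negative power of $|\xi|$.
\end{proof}

For $r_0\leq|z|\leq R$, the leading coefficient of
$Q_\sigma(z,\cdot)$ has modulus at least $1/R$. Factoring this
polynomial shows that, for each $\delta_1>0$, there is $\delta_2>0$
such that
\begin{equation}\label{eq:near-root}
 |Q_\sigma(z,\eta)|\leq\Lambda^{-\delta_1}
 \quad\Longrightarrow\quad
 \eta\text{ is within }\Lambda^{-\delta_2}
 \text{ of a root of }Q_\sigma(z,\cdot).
\end{equation}

\subsection{Slow variation}

\begin{definition}\label{def:steep}
A point $z$ with $|z|\leq R-1$ and $f(z)\ne0$ is \emph{steep} if
\begin{equation}\label{eq:steep}
 |v(z)|\geq\Lambda,\qquad|f(z)|\geq|v(z)|^{2\kappa},\qquad
 |v'(z)|\leq R^{-b-1}|v(z)|^2.
\end{equation}
A steep point at which $|f|=|v|^{2\kappa}$ is an \emph{edge point}.
\end{definition}

The steep points form a closed set, which contains $z_1$ by
\eqref{eq:start}. Since $|f|\geq\Lambda$ on this set, its distance
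from the origin tends to infinity with $n$.

We shall twice use the following observation. Given $A,B\in\C^\times$
and a choice of sign, there is $\omega$ with $|\omega|=1$ and
$\pm\Re\omega\geq1/2$ such that the angle between $A$ and $\omega B$
is at most $2\pi/3$. Then $|A+\omega Bt|\geq\frac12(|A|+|B|t)$ for
$t\geq0$. Consequently, if $h(0)=A$ and
$|\dot h-\omega B|\leq|B|/4$ on $[0,t]$, then
\begin{equation}\label{eq:angle}
 \tfrac14(|A|+|B|t)\leq|h(t)|\leq2(|A|+|B|t).
\end{equation}

\begin{proposition}[Slow variation]\label{prop:slow}
Every steep point satisfies $|v'|\leq R^b|v|$.
\end{proposition}
\begin{proof}
Suppose that the inequality fails at a steep point $z_0$, and put
$w=|v(z_0)|$. Let $\sigma$ be given by
Lemma~\ref{lem:newton}(i). Our assumption excludes $\sigma\leq1$, and
\eqref{eq:steep} excludes $\sigma\geq2$. We show that $1<\sigma<2$
forces $f$ to have a finite singularity.

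Choose a branch of $\log v$ near $z_0$, and set
\[
 \eta:=v'/v^\sigma,\qquad h:=v^{2-\sigma},\qquad\eta_0:=\eta(z_0).
\]
Thus $R^{-b}\leq|\eta_0|\leq R^b$. Choose $\omega$ as above, with
$\Re\omega\geq1/2$, for $A=h(z_0)$ and $B=(2-\sigma)\eta_0$. Follow
the trajectory of $\dot z=\omega/v(z)$ from $z_0$, continuing
$\log v$ along it. Then
\[
 |f|\geq w^{2\kappa}e^{t/2},\qquad\dot h=(2-\sigma)\omega\eta.
\]
Let $[0,t_*)$ be the maximal interval on which the trajectory exists
in the set $\{ff'\ne0\}$ and $|\eta-\eta_0|<|\eta_0|/4$.

Put $\tau=|B/A|=(2-\sigma)|v'(z_0)|/w^2\leq1$. On $[0,t_*)$,
\eqref{eq:angle} gives
\begin{equation}\label{eq:v-flow}
 |v|\asymp w(1+\tau t)^{1/(2-\sigma)}.
\end{equation}
The exponent exceeds $1$, so integrating $1/|v|$ yields
\begin{equation}\label{eq:z-flow}
 |z-z_0|\ll(w\tau)^{-1}\ll R^bw^{1-\sigma}.
\end{equation}
It follows that $r_0\leq|z|\leq R$, $|v|\geq\Lambda^{1/2}$,
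$|f|\geq|v|^\kappa$, and $|v'|\leq2R^b|v|^\sigma\leq|v|^2$ throughout
$[0,t_*)$.

By Lemma~\ref{lem:newton}(ii) and \eqref{eq:z-flow}, we have
$|Q_\sigma(z_0,\eta)|\leq\Lambda^{-\delta_1}$ on this interval, for a
fixed $\delta_1>0$. By \eqref{eq:near-root}, the continuous function
$\eta$ stays in a fixed union of $O(1)$ discs of radius
$\Lambda^{-\delta_2}$. Therefore
$|\eta-\eta_0|\ll\Lambda^{-\delta_2}$, and in particular
$|\eta-\eta_0|\leq|\eta_0|/8$.

The trajectory also stays in a compact set on which $|f|\geq1$ and
$|v|\geq1$. Hence $t_*=\infty$. Thus $f$ is unbounded in the disc
$|z|\leq R$, which is impossible.
\end{proof}

\section{Edge points}
\label{sec:edge}

We now locate the point at which the solution will be rescaled.
Proposition~\ref{prop:slow} shows that the third inequality in
\eqref{eq:steep} is strict at every steep point. This has the
following immediate consequence.

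\begin{lemma}[Continuation]\label{lem:continuation}
Consider a path in $|z|\leq R-1$ that starts at a steep point and
contains a point that is not steep. Its maximal initial arc of steep
points ends either at an edge point or at a point where
$|v|=\Lambda$.\qed
\end{lemma}

\begin{proposition}\label{prop:edge-exists}
There is an edge point with $|z|\leq2R/3$ and $|v|\geq\Lambda^2$.
\end{proposition}
\begin{proof}
At a steep point, Proposition~\ref{prop:slow} allows us to apply
Lemma~\ref{lem:newton}(ii) with $\sigma=1$. By \eqref{eq:near-root},
$v'/v$ is within $\Lambda^{-\delta_2}$ of a root of $Q_1(z,\cdot)$.
For large $|z|$, these roots are given by finitely many Puiseux
series, and distinct roots are at least $R^{-O(1)}$ apart. Along any
path of steep points starting at $z_1$, we therefore have
\begin{equation}\label{eq:branch}
 |v'/v-\alpha(z)|\leq\Lambda^{-\delta_2},
\end{equation}
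where $\alpha$ is the analytic continuation of the root selected at
$z_1$. Either $\alpha(z)=O(1/|z|)$, or $\alpha(z)$ is asymptotic to a
nonzero multiple of $z^{\gamma-1}$ with $\gamma>0$.

\smallskip\noindent\emph{The case $\alpha(z)=O(1/|z|)$.}
Follow the segment from $z_1$ to the origin, which is not steep. On
the initial arc of steep points, \eqref{eq:branch} shows that
$\log|v|$ varies by $O(\log R)$. Hence $|v|\geq\Lambda^2$ on this
arc, and Lemma~\ref{lem:continuation} gives the required point.

\smallskip\noindent\emph{The case $\gamma>0$.}
Put $v_1=v(z_1)$ and $\alpha_1=\alpha(z_1)$, so that
$|\alpha_1|\asymp R^{\gamma-1}$. There is a constant
$\theta\in(0,1/16)$ such that $|\alpha-\alpha_1|\leq|\alpha_1|/8$ on
the disc $|z-z_1|\leq\theta R$. Choose $\omega$ with
$\Re\omega\leq-1/2$ for $A=v_1$ and $B=\alpha_1$, and follow
$\dot z=\omega/v(z)$ from $z_1$. Along this trajectory,
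$\dot v=\omega v'/v$.

As long as the trajectory is steep and lies in the disc,
\eqref{eq:angle} and \eqref{eq:start} give
\[
 |v|\geq\tfrac14(|v_1|+|\alpha_1|t),\qquad
 0<\log|f|\leq R|v_1|-t/2.
\]
Thus $t<2R|v_1|$, and
\[
 |z-z_1|\leq\frac4{|\alpha_1|}\log(1+2R|\alpha_1|)
 \ll R^{1-\gamma}\log R=o(R).
\]
The trajectory must therefore leave the steep set before it leaves
the disc. At the end of its initial steep arc we have
$|v|\geq|v_1|/4\geq\Lambda^2$, so Lemma~\ref{lem:continuation}
applies again.
\end{proof}

\begin{corollary}[A locally maximal edge point]\label{cor:edge}
There is an edge point $z_0$ with $|z_0|\leq3R/4$ and
$w:=|v(z_0)|\geq\Lambda^2$ such that $|v|<2w$ at every edge point
within distance $w^{-1/2}$ of $z_0$.
\end{corollary}
\begin{proof}
Start at the point given by Proposition~\ref{prop:edge-exists}.
Whenever the last condition fails, move to an edge point that
violates it. Each move at least doubles $|v|$, so the total
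displacement is $O(\Lambda^{-1})$. The process stops because
$|v|^{2\kappa}=|f|\leq M(R,f)$ at edge points.
\end{proof}

\section{Approximate periodicity}
\label{sec:periodic}

Fix $z_0$ and $w$ as in Corollary~\ref{cor:edge}, and set
\[
 f_0:=f(z_0),\quad v_0:=v(z_0),\quad q:=\ell!,\quad
 L:=w^{1/4},\quad\eps:=w^{-1/3}.
\]
Thus $|f_0|=w^{2\kappa}$ and $\eps L\to0$. We study the entire
function
\[
 \phi(s):=\frac1{f_0}\,f\Bigl(z_0+\frac{qs}{v_0}\Bigr).
\]
Write $\partial=d/ds$ and $\Delta\psi(s)=\psi(s+2\pi i)-\psi(s)$.

\subsection{The return map}

\begin{lemma}\label{lem:return}
We have
\begin{equation}\label{eq:leading}
 \phi(s)=e^{qs}+O(\eps)\qquad(|s|\leq1/2).
\end{equation}
For each integer $N\geq0$,
\begin{equation}\label{eq:differences}
 |\Delta^N\phi(it)|\ll_N\eps^N\qquad(t\in\R,\ |t|\leq L).
\end{equation}
\end{lemma}
\begin{proof}
Consider the convex domain
\[
 \Omega:=\{(z,\xi,U):|z-z_0|<1,\ |\xi/v_0-1|<\tfrac12,\ \Re U>-2\}.
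\]
On $\Omega$, condition \eqref{eq:range} holds with $y=f_0e^{qU}$. The
roots of $H(z,\xi,\cdot\,,f_0e^{qU})$ are therefore $\ell$ holomorphic
functions on $\Omega$ whose values are everywhere distinct.
Translation of $U$ by $2\pi i/q$ permutes them. Since $q=\ell!$, each
has period $2\pi i$ in $U$.

Let $A(z,\xi,U)$ be the root with $A(z_0,v_0,0)=v'(z_0)$. By
Lemma~\ref{lem:newton}(i), $|A/\xi|$ takes no value in
$(R^b,R^{b+1}]$. Indeed, an exponent $\sigma\leq1$ gives
$|A/\xi|\leq R^b$, whereas $\sigma>1$ gives
$|A/\xi|\geq R^{-b}\Lambda^{(\sigma-1)/2}$.
Proposition~\ref{prop:slow} and connectedness now show that
$|A|\leq R^b|\xi|\leq2R^bw$ on $\Omega$.

With $z=z_0+qs/v_0$, define near $s=0$
\[
 x_1:=z-z_0,\qquad x_2:=w^{1/2}\Bigl(\frac{v(z)}{v_0}-1\Bigr),\qquad
 x_3:=\frac1q\log\phi(s)-s.
\]
Then $\mathbf x=(x_1,x_2,x_3)$ vanishes at $s=0$ and satisfies
\begin{equation}\label{eq:system}
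\begin{gathered}
 \partial x_1=\frac q{v_0},\qquad\partial x_3=w^{-1/2}x_2,\\
 \partial x_2=\frac{qw^{1/2}}{v_0^2}\,
 A\bigl(z_0+x_1,\ v_0(1+w^{-1/2}x_2),\ s+x_3\bigr).
\end{gathered}
\end{equation}
The right-hand sides are holomorphic for $\Re s>-1$ and $\mathbf x$
in the unit polydisc. They have period $2\pi i$ in $s$ and modulus at
most $\eps$. The solution thus extends along rays from the origin to
the set where $\Re s>-1$ and $|s|\leq2L$. There it satisfies
\[
 \max_j|x_j(s)|\leq\eps|s|,\qquad\phi(s)=e^{qs}e^{qx_3(s)}.
\]
This proves \eqref{eq:leading}, and also \eqref{eq:differences} for
$N=0$.

Fix $N\geq1$ and a real $t$ with $|t|\leq L$. Let $\Pi$ be the
solution map of \eqref{eq:system} from time $it$ to time $it+2\pi i$.
It is holomorphic on the polydisc of radius $1/2$, and it moves each
coordinate by at most $2\pi\eps$. By periodicity,
$\mathbf x(it+2\pi ij)=\Pi^j(\mathbf x(it))$ for $0\leq j\leq N$.
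Writing $\mathcal Dh=h\circ\Pi-h$, we obtain
\[
 \Delta^N\phi(it)=e^{iqt}\,(\mathcal D^Ne^{qx_3})(\mathbf x(it)).
\]
If $h$ is holomorphic and bounded by $B$ on a polydisc of radius
$r\leq1/2$, Cauchy's estimates give $|\mathcal Dh|\ll_N\eps B$ on the
polydisc of radius $r-1/(4N)$. After $N$ steps, we find that
$|\mathcal D^Ne^{qx_3}|\ll_N\eps^N$ on the polydisc of radius $1/4$.
This polydisc contains $\mathbf x(it)$, so \eqref{eq:differences}
follows.
\end{proof}

\subsection{Bounded exponential type}

The system \eqref{eq:system} gives no information far to the left of
the imaginary axis. There we use the fact that $f$ is entire,
together with the choice of $z_0$.

\begin{proposition}\label{prop:type}
Put $J=126q$. For each integer $N\geq0$,
\[
 |\Delta^N\phi(s)|\ll_N\eps^Ne^{J|s|}\qquad(|s|\leq L/3).
\]
\end{proposition}
\begin{proof}
Define $K$ as in Lemma~\ref{lem:contact} for the disc with center
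$z_0$ and radius $\rho=qL/w$. This is the disc $|s|\leq L$. We claim
that $K\leq10qL$.

Suppose otherwise, and let $z_2$ be a point at which $K$ is attained.
We have $\log|f|\leq2K$ for $|s|\leq L/2$. On the imaginary diameter,
\eqref{eq:differences} gives
$\log|f|\leq2\kappa\log w+O(1)\leq K/2$. By Lemma~\ref{lem:two},
\[
 \log|f|\leq K/2+6K|s|/L\qquad(|s|\leq L/2).
\]
Since $u:=\log|f(z_2)|\geq K$, it follows that
$|z_2-z_0|\geq\rho/12$. Lemma~\ref{lem:contact} and the inequality
$u\geq w^{1/4}$ now give
\[
 10w<|v(z_2)|\leq u^2w\leq u^6,\qquad
 |v'(z_2)|\leq\frac{24}K\,|v(z_2)|^2.
\]
As $K\geq\Lambda^{1/2}$, the point $z_2$ is steep.

Follow the segment from $z_2$ to $z_0$. On its initial arc of steep
points, Proposition~\ref{prop:slow} shows that $\log|v|$ varies by at
most $R^b\rho=o(1)$. Hence $|v|\geq2w$ on this arc, which
consequently does not reach $z_0$. By Lemma~\ref{lem:continuation},
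it ends at an edge point. Since $\rho\leq w^{-1/2}$, this contradicts
Corollary~\ref{cor:edge} and proves the claim.

The claim gives $\log|\phi|\leq20qL$ for $|s|\leq L/2$. Thus
$\log|\Delta^N\phi|\leq20qL+N$ for $|s|\leq L/3$. Apply
Lemma~\ref{lem:two} on this disc, with the bound
$A=N\log\eps+O_N(1)$ from \eqref{eq:differences} and with
$B=A+21qL$. The result is $\log|\Delta^N\phi(s)|\leq A+126q|s|$.
\end{proof}

\subsection{Finitely many frequencies}

The constant $J$ does not depend on $N$. This allows us to replace
$\Delta$ by a single differential operator. Put
\[
 p(X):=\prod_{m=-J}^{J}(X-m).
\]

\begin{proposition}\label{prop:frequencies}
For all integers $j,\nu\geq0$,
\[
 \bigl|(\partial^\nu p(\partial)^j\phi)(0)\bigr|\ll_{j,\nu}\eps^j.
\]
\end{proposition}
\begin{proof}
Let $G(t)=p(-d/dt)(e^t-1)^{-1}$. This function has period $2\pi i$,
and its poles are the integer multiples of $2\pi i$. Expand
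$(e^t-1)^{-1}$ in a geometric series in each of the half-planes
$\pm\Re t>0$. The operator removes the terms $e^{mt}$ with
$|m|\leq J$, so
\begin{equation}\label{eq:kernel}
 |G(t)|\ll e^{-(J+1)|\Re t|}
\end{equation}
at distance at least $1$ from the poles.

For entire $\psi$, integration by parts shows that the residue of
$G(t)\psi(s+t)$ at $t=0$ is $p(\partial)\psi(s)$. Put $S=L^{1/2}$,
and integrate over the boundary of the rectangle with vertices
$\pm S\pm\pi i$. Combining the two horizontal sides gives
\begin{equation}\label{eq:rectangle}
\begin{split}
 |p(\partial)\psi(s)|\leq{}&
 \int_{-S}^{S}|G(t-\pi i)|\,|\Delta\psi(s+t-\pi i)|\,dt\\
 &+\sum_{\pm}\int_{-\pi}^{\pi}|G(\pm S+it)|\,|\psi(s\pm S+it)|\,dt.
\end{split}
\end{equation}

We prove by induction on $j$ that, for every $N\geq0$,
\begin{equation}\label{eq:induction}
 |p(\partial)^j\Delta^N\phi(s)|\ll_{j,N}\eps^{j+N}e^{J|s|}
 \qquad(|s|\leq L/3-2jS).
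\end{equation}
The case $j=0$ is Proposition~\ref{prop:type}. For the inductive
step, take $\psi=p(\partial)^j\Delta^N\phi$ in \eqref{eq:rectangle},
and use \eqref{eq:kernel}. By the case $(j,N+1)$, the first integral
is $O_{j,N}(\eps^{j+N+1}e^{J|s|})$. By the case $(j,N)$, the other
two are $O_{j,N}(e^{-S}\eps^{j+N}e^{J|s|})$. Since $e^{-S}\leq\eps$,
this completes the induction. Take $N=0$ in \eqref{eq:induction} and
apply Cauchy's estimates on the unit disc.
\end{proof}

\section{An exact expansion over an asymptotic field}
\label{sec:field}

We now let $n$ tend to infinity in a way that retains every power of
$w$. The outcome no longer involves any estimates.

\begin{proposition}[Exact expansion]\label{prop:expansion}
There are a differential field $\E(\zeta)$, in which $\E$ is a
differential subfield, $\zeta$ is transcendental over $\E$, and
$\zeta'/\zeta\in\E$, and an embedding of differential fields
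$\iota:F\to\E(\zeta)$ such that
\[
 \iota(k)\subseteq\E,\qquad\iota(f)\notin\E,\qquad
 \iota(f)\in\sum_{m=-J}^{J}\E\,\zeta^m.
\]
\end{proposition}
\begin{proof}
We first construct the field, then expand $f$, and finally prove
injectivity.

\smallskip\noindent\emph{The field.}
Write $w_n$ for $w$, and fix a nonprincipal ultrafilter $\mathcal U$
on the indices $n$. On the ring of complex sequences $x=(x_n)$ with
$|x_n|\leq w_n^{O(1)}$, the formula
\[
 |x|_*:=\lim_{\mathcal U}|x_n|^{1/\log w_n}
\]
defines a multiplicative ultrametric seminorm. The quotient by its
kernel is a field. Indeed, if $|x|_*>0$, then $1/x_n$ is bounded by a
fixed power of $w_n$ on a set in $\mathcal U$. Let $\K$ be the
completion of this field. The absolute value is trivial on the
constant sequences, so the residue field has characteristic zero.

Let $\mathcal B\subset\K[[s]]$ be the ring of series with bounded
coefficients. It is complete for the supremum norm $\norm{\cdot}$,
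which is submultiplicative. Every polynomial in $\partial$ with
rational coefficients has operator norm at most $1$, and
$\norm{e^{ms}}=1$ for every integer $m$.

Let $\mathcal T\subset\mathcal B$ be the subring of series whose
coefficients tend to zero. Since nonzero integers have absolute value
$1$, a series $c\in\mathcal B$ lies in $\mathcal T$ exactly when
$\norm{\partial^jc}\to0$. We take $\E$ to be the fraction field of
$\mathcal T$, and $\zeta=e^s$.

An element of $\mathcal T$ of norm at most $1$ reduces to a
polynomial over the residue field. A nontrivial relation
$\sum_mc_m\zeta^m=0$ over $\mathcal T$ can be scaled so that its
largest coefficient in $\K$ has absolute value $1$. Its reduction
would make $e^s$ algebraic over a polynomial ring in $s$ in
characteristic zero. Hence $\zeta$ is transcendental over $\E$.

\smallskip\noindent\emph{The expansion.}
Let $z_*,f_*,v_*\in\K$ be the classes of the sequences $z_0,f_0,v_0$.
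Since $|z_0|\to\infty$ and $|z_0|\leq R\leq w^{1/(2n)}$, we have
\begin{equation}\label{eq:values}
 |f_*|_*=e^{2\kappa},\qquad|v_*|_*=e,\qquad
 |g(z_*)|_*=1\quad(0\ne g\in\C[z]).
\end{equation}
The Taylor coefficients of $\phi$ define a series $\Phi\in\K[[s]]$.
Proposition~\ref{prop:frequencies} and \eqref{eq:leading} give
\begin{equation}\label{eq:limit}
 \norm{p(\partial)^j\Phi}\leq e^{-j/3}\quad(j\geq0),\qquad
 \norm{\Phi-\zeta^q}\leq e^{-1/3}.
\end{equation}
The implied constants in those estimates have no effect on
$|\cdot|_*$.

For $|m|\leq J$ and $j\geq1$, choose $\pi_{m,j}\in\Q[X]$ congruent to
$1$ modulo $(X-m)^j$ and to $0$ modulo $(X-m')^j$ for all other roots
$m'$ of $p$. The polynomials
\[
 \pi_{m,j+1}-\pi_{m,j},\qquad1-\sum_m\pi_{m,j},\qquad
 (X-m)^j\pi_{m,j'}\quad(j'\geq j)
\]
are divisible by $p^j$. By \eqref{eq:limit}, the limits
$\Phi_m=\lim_j\pi_{m,j}(\partial)\Phi$ exist in $\mathcal B$, their
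sum is $\Phi$, and $\norm{(\partial-m)^j\Phi_m}\leq e^{-j/3}$. It
follows that $c_m:=e^{-ms}\Phi_m$ belongs to $\mathcal T$, and
\begin{equation}\label{eq:Laurent}
 \Phi=\sum_{m=-J}^{J}c_m\zeta^m.
\end{equation}
The reduction of $\Phi$ is $e^{qs}$, which is not a polynomial. Thus
$c_m\ne0$ for some $m\ne0$, and $\Phi\notin\E$.

Give $\K((s))$ the derivation $(v_*/q)\partial$. It preserves $\E$,
and $\zeta'/\zeta=v_*/q$. Let $\mathcal R=\C[z,f,f',f'',\ldots]$.
Taking the Taylor coefficients of $g(z_0+qs/v_0)$, for
$g\in\mathcal R$, defines a homomorphism of differential rings
$\iota:\mathcal R\to\K[[s]]$ with
\[
 \iota(z)=z_*+qs/v_*,\qquad\iota(f)=f_*\Phi.
\]
By \eqref{eq:Laurent}, its image lies in
$\mathcal T[\zeta,\zeta^{-1}]$.

\smallskip\noindent\emph{Injectivity.}
Consider a nonzero element $\sum_{i,j}g_{ij}(z)f^i(f')^j$ of
$\C[z,f,f']$. By \eqref{eq:values} and \eqref{eq:limit}, each of its
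nonzero terms has an image of the form
\[
 \gamma_{ij}\bigl(\zeta^{q(i+j)}+\beta_{ij}\bigr),\qquad
 \norm{\beta_{ij}}<1,\qquad
 |\gamma_{ij}|_*=e^{2\kappa(i+j)+j},
\]
where $\gamma_{ij}=g_{ij}(z_*)f_*^{i+j}v_*^j$. The terms for which
$|\gamma_{ij}|_*$ is maximal have distinct values of $i+j$. After
division by one such $\gamma_{ij}$, the image of the sum therefore
reduces to a nontrivial linear combination of distinct exponentials.
It is nonzero.

Thus $\iota$ is injective on $\C[z,f,f']$. The domain $\mathcal R$ is
algebraic over this subring, so each of its nonzero ideals meets the
subring nontrivially. Hence $\iota$ is injective and extends to $F$.
\end{proof}

\section{Descent to transcendence degree one}
\label{sec:descent}

The field $\E$ is very large, and its elements are not meromorphic
functions. The results of this section show that it nevertheless
meets $F$ in more than the algebraic functions. They are purely
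algebraic, and all fields have characteristic zero. If $V$ and a
field $K$ lie in a common field, $KV$ denotes the $K$-linear span of
$V$.

\begin{lemma}\label{lem:two-fields}
Let $V$ be a subset of an extension of a field $k_1$, and let
$c_1,c_2$ be elements of this extension that are algebraically
independent over $k_1$. If $k_1(c_i)V$ is finite-dimensional over
$k_1(c_i)$ for $i=1,2$, then $k_1V$ is finite-dimensional over $k_1$.
\end{lemma}
\begin{proof}
Identify $k_1(c_1,c_2)V$ with $k_1(c_1,c_2)^N$. Choose a finite
subset of $V$ that spans both $k_1(c_1)V$ and $k_1(c_2)V$. After
multiplying the coordinates by a common denominator, we may assume
that its elements have polynomial coordinates of degree at most $d$.

Each coordinate of an element of $V$ is then a polynomial of degree
at most $d$ in $c_2$ over $k_1(c_1)$. It is also a polynomial of
degree at most $d$ in $c_1$ over $k_1(c_2)$. It therefore belongs to
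$k_1[c_1,c_2]$ and has degree at most $d$ in each variable.
\end{proof}

\begin{proposition}[Descent]\label{prop:descent}
Let $k\subseteq\E$ be fields, and let $\zeta$ be transcendental over
$\E$. Let $F\subseteq\E(\zeta)$ be a finitely generated extension of
$k$ of transcendence degree two, with $F\not\subseteq\E$. Suppose
that
\[
 V\subseteq F\cap\sum_{m=-J}^{J}\E\,\zeta^m
\]
is an infinite-dimensional $k$-vector space. Then there is
$u\in F\cap\E$, transcendental over $k$, such that $k(u)V$ is
finite-dimensional over $k(u)$.
\end{proposition}
\begin{proof}
Replace $\E$ by the field generated over $k$ by the coefficients of a
finite set of generators of $F$. The hypotheses persist, and $\E/k$
is now finitely generated. Let $\mathbf t=(t_1,\ldots,t_r)$ be a
maximal tuple in $\E$ that is algebraically independent over $F$, and
put $k_1=k(\mathbf t)$ and $F_1=F(\mathbf t)$.

The field $\E$ is algebraic over $F_1$, and $\zeta$ is algebraic over
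$\E(g)$ for any $g\in F\setminus\E$. We may therefore work in an
algebraic closure of $F_1$ containing $\E(\zeta)$. The transcendence
degree of $\E(\zeta)$ over $k_1$ is two, so that of $\E$ is one.
Since $F$ and $k_1$ are linearly disjoint over $k$, the space $k_1V$
is infinite-dimensional over $k_1$.

Call an element $c$ of the algebraic closure \emph{admissible} if it
is transcendental over $k_1$ and $k_1(c)V$ is finite-dimensional over
$k_1(c)$. We have two rules.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.7em]
\item Any two admissible elements are algebraically dependent over
$k_1$, by Lemma~\ref{lem:two-fields}.
\item If $c$ is admissible, and $\tilde c$ is algebraic over $k_1(c)$
but not over $k_1$, then $\tilde c$ is admissible. Indeed,
$k_1(c,\tilde c)$ is a finite extension of $k_1(\tilde c)$.
\end{enumerate}

Choose $c\in\E$ transcendental over $k_1$. It is admissible because
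$\E/k_1(c)$ is finite and $\E V$ is finite-dimensional. Its
conjugates over $F_1$ are also admissible. By (a), the coefficients
of its minimal polynomial over $F_1$ are algebraic over $k_1(c)$. At
least one of them is transcendental over $k_1$. By (b), we obtain an
admissible element $g(\mathbf t)\in F(\mathbf t)$.

It remains to remove $\mathbf t$. Let $x,y$ be a transcendence basis
of $F/k$, and let $\tilde{\mathbf t}$ be a second tuple of
indeterminates. Extend $\partial_x$ and $\partial_y$ to
$F(\mathbf t,\tilde{\mathbf t})$ so that they annihilate both tuples,
and write
\[
 \{g_1,g_2\}:=\partial_xg_1\,\partial_yg_2
 -\partial_yg_1\,\partial_xg_2.
\]
Two elements of $F_1$ are algebraically dependent over $k_1$ exactly
when their bracket vanishes.

For $\mathbf a\in\Q^r$, translation of $\mathbf t$ by $\mathbf a$
fixes $V$ and preserves $k_1$. Thus $g(\mathbf t+\mathbf a)$ is
admissible, and (a) gives
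$\{g(\mathbf t),g(\mathbf t+\mathbf a)\}=0$. By Zariski density,
\[
 \{g(\mathbf t),g(\tilde{\mathbf t})\}=0.
\]
Choose $\mathbf a\in\Q^r$ such that $u=g(\mathbf a)\in F$ is defined
and $(\partial_xu,\partial_yu)\ne(0,0)$. This is possible because
$(\partial_xg,\partial_yg)\ne(0,0)$. Then $u$ is transcendental over
$k_1$, and $\{g(\mathbf t),u\}=0$. By (b), $u$ is admissible.

By (a), $u$ is algebraic over $k_1(c)\subseteq\E$. Since $\E$ is
algebraically closed in $\E(\zeta)$, we have $u\in\E$. Finally, $F$
and $k_1(u)$ are linearly disjoint over $k(u)$, so $k(u)V$ is
finite-dimensional over $k(u)$.
\end{proof}

\section{The growth bound and its consequences}
\label{sec:consequences}

We return to $k=\C(z)$ and apply the descent to the space spanned by
the derivatives of $f$.

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Identify $F$ with its image under the embedding of
Proposition~\ref{prop:expansion}. Put $V=\sum_{j\geq0}kf^{(j)}$. An
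entire solution of a linear differential equation with rational
coefficients has finite order, by Gronwall's inequality along rays.
Hence $\dim_kV=\infty$. The space $\sum_{|m|\leq J}\E\zeta^m$
contains $f$ and is stable under differentiation, so it contains $V$.
Proposition~\ref{prop:descent} therefore applies.

Let $F_0=F\cap\E$. This is a differential field containing an element
$u$ transcendental over $k$. Since $f$ is transcendental over $\E$,
the transcendence degree of $F_0/k$ is exactly one. Each $g\in F_0$
is thus algebraically dependent with $g'$ over $k$, and
Lemma~\ref{lem:goldberg} gives $F_0\subseteq\Ffin$.

The function $f$ has infinite order, so it is transcendental over
$\Ffin$. Hence $\Ffin$ also has transcendence degree one, and its
elements satisfy equations of order at most one. The
finite-dimensionality of $k(u)V$ gives \eqref{eq:linear}, with
coefficients in $k(u)\subseteq\Ffin$.
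\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
We may assume that $P$ is irreducible. Solutions of finite order
satisfy the bound for every $c>0$, so we consider only solutions of
infinite order. For each of them, $X_j\mapsto f^{(j)}$ defines an
isomorphism of differential fields $F_P\to F$ over $k$.

Apply Theorem~\ref{thm:structure} to one such solution, and transport
\eqref{eq:linear} by these isomorphisms. Every solution of infinite
order then satisfies an equation \eqref{eq:linear} whose coefficients
solve a fixed list of first-order equations. By
Lemma~\ref{lem:goldberg}, their orders are smaller than a number
$\lambda>0$ depending only on $P$.

Write $a_j=g_j/h$, where $g_j$ and $h$ are entire of order smaller
than $\lambda$. Let $z_\nu$ be the nonzero zeros of $h$, so that
$\sum_\nu|z_\nu|^{-\lambda}<\infty$. The minimum modulus theorem
\cite[\S~8.71]{Titchmarsh} gives $|h(z)|\geq\exp(-|z|^\lambda)$ for
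large $z$ outside the discs $|z-z_\nu|\leq|z_\nu|^{-\lambda}$. Thus
\[
 |a_j(z)|\leq\exp(2|z|^\lambda)
\]
for all such $z$.

Since the radii are summable, some ray from the origin eventually
avoids the discs. For every large $r$, there is also a circle
$|z|=\tilde r$, with $r\leq\tilde r\leq r+1$, that avoids them. Apply
Gronwall's inequality to $(f,f',\ldots,f^{(m-1)})$, first along the
ray from a fixed point and then around the circle. We obtain
\[
 \log M(r,f)\leq\log M(\tilde r,f)
 \ll r\exp\bigl(2(r+1)^\lambda\bigr).
\]
The theorem follows with $c=\lambda+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:primitive}]
If $f$ were an entire solution of infinite order, then $F\cong F_P$,
and $\Ffin$ would be a differential subfield of the excluded kind.
\end{proof}

\subsection{Meromorphic solutions with a Picard value}

\begin{corollary}\label{cor:picard}
Let $g$ be a meromorphic solution on $\C$ of an algebraic
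differential equation of order at most two. If $g$ takes some value
in $\C\cup\{\infty\}$ only finitely often, then
$T(r,g)\leq\exp(r^c)$ for some $c>0$ and all large $r$.
\end{corollary}
\begin{proof}
After a M\"obius transformation and multiplication by a nonzero
polynomial, $g$ becomes an entire function $f$. We have
$k(f,f',f'')=k(g,g',g'')$, so $f$ also satisfies an equation of order
at most two. Since $T(r,g)\leq\log^+M(r,f)+O(\log r)$, the result
follows from Theorem~\ref{thm:growth}.
\end{proof}

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
Neither the exponent $c$ in Theorem~\ref{thm:growth} nor the integer
$m$ in Theorem~\ref{thm:structure} can be bounded independently of
$P$.
\end{proposition}
\begin{proof}
For $d\geq1$, the function $f=\exp\exp(z^d)$ satisfies
\[
 z\bigl(ff''-(f')^2\bigr)=(d-1+dz^d)ff',
\]
and $M(r,f)=\exp\exp(r^d)$. Thus $c\geq d$ for this equation.

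Next let $f=\sum_{j=1}^d\exp(je^z)$. This function has infinite
order. It lies in the differential field $k(e^z,\exp e^z)$ of
transcendence degree two, so it satisfies a second-order equation.
The functions $\exp(je^z)$ are linearly independent over the field of
meromorphic functions of finite order. A linear differential operator
over that field maps each of them to a multiple of itself. If it
annihilates $f$, it therefore annihilates all $d$ of them, and its
order is at least $d$.
\end{proof}

\section{Scope of the result}

Theorem~\ref{thm:growth} settles the growth conjecture for entire
solutions in order two. We do not prove it in order three or higher.
The restriction is used in two places. In Section~\ref{sec:large},
the leading part of the equation relates $v$ to $v'$ alone, so its
branches are governed by a Newton polygon. In
Section~\ref{sec:descent}, the field $F$ is the function field of a
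surface.

\subsection*{Further questions}
\noindent
Bank's conjecture asks for the bound $T(r,g)\leq\exp(r^c)$ for every
meromorphic solution of a second-order equation; see
\cite{Bank,CH}. Corollary~\ref{cor:picard} proves it when $g$ has a
Picard value. In general, rescaled solutions may be elliptic
functions, and Proposition~\ref{prop:type} would need a replacement.

It is also natural to ask whether a form of
Theorem~\ref{thm:structure} holds in every order. If an entire
function of infinite order satisfies \eqref{eq:ade}, must its
differential field contain a transcendental meromorphic function of
finite order?

\end{document}
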